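\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}{Lemma}[section]
\def\eps{\epsilon}
\def\AA{{\mathcal A}}
\def\BB{{\mathcal B}}
\def\GG{{\mathcal G}}
\def\KK{{\mathcal K}}
\def\MM{{\mathcal M}}
\def\NN{{\mathcal N}}
\def\RR{{\mathcal R}}
\def\TT{{\mathcal T}}
\def\UU{{\mathcal U}}
\def\bb{{\mathsf b}}
\def\X{{\mathsf X}}
\def\K{{\mathsf K}}
\def\E{{\mathsf E}}
\def\J{{\mathsf J}}
\def\mm{{\mathfrak m}}
\def\one{{\mathbf 1}}
\def\R{{\mathbb R}}
\def\D{{\mathrm D}}
\def\RD{{\R^\D}}
\def\SD{{{\mathbb S}^{\D-1}}}
\def\Ex{{\mathbb E}}
\def\dd{\,\mathrm d}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title[Global Maxwellians of arbitrary mass]{Stability of Global Maxwellians of Arbitrary Mass for the Cutoff Boltzmann Equation over $\RD$}
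\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every global Maxwellian of finite mass is nonlinearly stable for the cutoff Boltzmann equation over $\RD$. The exponent $\beta$ of the collision kernel is arbitrary in $(-\D,2]$, and the perturbations are merely measurable. The solutions scatter. For very soft potentials, $\beta\le1-\D$, their asymptotic states are locally in equilibrium. The stability estimate loses an arbitrarily small part of the Gaussian weight. We show that this loss can be avoided if and only if $1-\D<\beta<1$, or $\beta=1$ and the mass is strictly below a critical value defined by a neutron transport problem.
\end{abstract}

\maketitle

\section{Introduction}

A rarefied gas expanding into $\RD$, $\D\ge2$, has a phase space density $F(v,x,t)$ which obeys the Boltzmann equation
\begin{equation}\label{BE}
\X F=\BB(F,F)\,,\qquad \X:=\partial_t+v\cdot\nabla_x\,.
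\end{equation}
Transport dilutes the gas, while collisions drive it towards local equilibrium. Some solutions remain in local equilibrium throughout the expansion.

\begin{Def}
A global Maxwellian is a positive function $\MM$ of finite mass such that $\X\MM=0=\BB(\MM,\MM)$.
\end{Def}

Suppose that the collision kernel is homogeneous of degree $\beta$ in the relative velocity. Bardos, Gamba, Golse and Levermore \cite{BGGL} proved that $F/\MM$ stays uniformly close to $1$ if it is so initially, and they constructed a scattering operator near $\MM$. They made two assumptions: $1-\D<\beta\le1$, and the mass of $\MM$ is small.

Together these assumptions say that each particle is unlikely to collide at all. The collision frequency of $\MM$ along a trajectory is proportional to the mass and decays like $t^{-\D-\beta}$. Hence every particle collides infinitely often if $\beta\le 1-\D$. At the other end of the range, a fast particle crossing the gas collides about $|v|^{\beta-1}$ times.

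\smallskip\noindent
\textbf{Problem.} \textit{For which masses and which exponents $\beta$ is $\MM$ stable? When does the ratio $F/\MM$ remain close to $1$?}

\smallskip
We answer both questions for all masses and all $\beta\in(-\D,2]$.

\section{Main results}

\subsection{Background on global Maxwellians}

By Levermore's classification (see \cite[\S\S2.1 and 2.4]{BGGL}), a global Maxwellian of mass $m$ is, after a Galilean transformation, of the form $\MM=m(2\pi)^{-\D}\sqrt{\det Q}\,e^{-q}$ with
$$
q=\tfrac12a_0|v|^2+\tfrac12a_2|x-tv|^2+(x-tv)\cdot(a_1I+B)v\,.
$$
Here $a_0,a_2>0$, $B^T=-B$, and $Q:=(a_0a_2-a_1^2)I+B^2$ is positive definite. Write $M[\rho,u,\theta](v):=\rho(2\pi\theta)^{-\D/2}e^{-|v-u|^2/2\theta}$, and set
$$
\theta:=\frac1{a_2t^2-2a_1t+a_0}\,,\quad u:=\theta\big((a_2t-a_1)x+Bx\big)\,,\quad y:=\sqrt\theta\,x\,,\quad w:=\frac{v-u}{\sqrt\theta}\,.
$$
Then $\MM=M[\rho,u,\theta]$ with $\rho=m\theta^{\D/2}\sqrt{\det(Q/2\pi)}\,e^{-y\cdot Qy/2}$. Since $QB$ is skew-symmetric, a direct computation gives
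\begin{equation}\label{ids}
2q=|w|^2+y\cdot Qy\,,\quad \X q=0\,,\quad \X y=\theta(w+By)\,,\quad \X|w|^2=-2\theta\,Qy\cdot w\,.
\end{equation}
For $0<\alpha\le1$, the function $\MM^\alpha$ is again a global Maxwellian, and we use the norms
$$
|f|_\alpha:=\|f/\MM(0)^\alpha\|_{L^\infty_{v,x}}\,,\qquad \|F\|_\alpha:=\|F/\MM^\alpha\|_{L^\infty_{v,x,t}}\,.
$$
The norms in \cite{BGGL} are those with $\alpha=1$. Below, $C$ and $c$ are positive constants which may depend on $\MM$ and on the kernel, and $\<w\>:=(1+|w|^2)^{1/2}$.

\subsection{Assumptions on the collision kernel}

Throughout the paper,
$$
\bb(z,\omega)=|z|^\beta\,\hat\bb\big(\omega\cdot\tfrac z{|z|}\big)\,,\qquad -\D<\beta\le2\,,\qquad \gamma:=\D+\beta\,.
$$
The function $\hat\bb\ge0$ is even, and $\bar\bb:=\int_\SD\hat\bb(\omega\cdot n)\dd\omega\in(0,\infty)$. When $\beta\le1-\D$ we also assume that $\hat\bb>0$ a.e. Hard spheres correspond to $\beta=1$.

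Let $z=v-v_*$, $v'=v-(z\cdot\omega)\omega$ and $v'_*=v_*+(z\cdot\omega)\omega$. With the usual abbreviations, $\BB=\BB_+-\BB_-$, where
$$
\BB_+(F,G)=\iint\bb F'G'_*\,,\qquad\BB_-(F,G)=F\AA(G)\,,\qquad\AA(G)=\iint\bb G_*\,.
$$
These integrals are taken in $\dd\omega\dd v_*$. In terms of $h:=F/\MM-1$, equation \eqref{BE} reads
\begin{equation}\label{heq}
\X h+\AA(\MM)h=\NN(h):=\iint\bb\MM_*\,(h'+h'_*-h_*+h'h'_*-hh_*)\,.
\end{equation}

\subsection{Mild solutions}

Set $F^\sharp(v,x,t):=F(v,x+tv,t)$. A mild solution satisfies \eqref{BE} in integrated form along almost every characteristic. Time integrals of functions of $(v,x,t)$ are always taken along characteristics.

\begin{Def}
A mild solution on an interval $I$ is admissible if $\|F\|_\alpha<\infty$ for some $\alpha\in(0,1]$. Equivalently, $|F|$ is bounded by some global Maxwellian.
\end{Def}

We shall use the following consequence of the conservation laws and the H theorem \cite[\S2.3]{BGGL}. If a solution satisfies $c\MM\le F\le C\MM$ on a bounded interval, then $\iint qF\dd v\dd x$ is constant there and $\iint(F\ln(F/\MM)-F+\MM)\dd v\dd x$ is nonincreasing.

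\subsection{Dispersion and collisions}

The linearized collision terms, other than the damping term, are controlled by
$$
\Lambda_\alpha:=\MM^{-\alpha}\big(\BB_+(\MM,\MM^\alpha)+\BB_+(\MM^\alpha,\MM)+\MM\AA(\MM^\alpha)\big)\,.
$$
One has $\Lambda_1=3\AA(\MM)$. For $\alpha<1$ there is a gain at large velocities.

\begin{Lem}\label{L1}
(a) One has $\BB_\pm(\MM^\alpha,\MM^\alpha)=\MM^\alpha\AA(\MM^\alpha)$ and, locally uniformly in $\alpha\in(0,1]$,
$$
\AA(\MM^\alpha)\asymp\theta^{\gamma/2}\<w\>^\beta e^{-\alpha y\cdot Qy/2}\,.
$$
(b) For $\alpha$ in a compact subset of $(0,1)$, one has $\Lambda_\alpha\le\varpi(|w|)\AA(\MM)$, where $\varpi$ is bounded and tends to $0$ at infinity.

\noindent
(c) For each $c>0$, the integral $\int_\R\theta\<w\>e^{-c|y|^2}\dd t$ is bounded uniformly over all characteristics.
\end{Lem}

We say that a closed interval $I\subset[-\infty,+\infty]$ has \emph{finite collision time} if $\int_I\theta^{\gamma/2}\dd t<\infty$. This holds for every $I$ if $\beta>1-\D$, and only for bounded $I$ otherwise. By (a), if $F$ is an admissible solution on such an interval, then $F^\sharp$ has limits at the endpoints, a.e. and in $L^1$. Thus $F^\sharp(t)$ is defined for all $t\in I$.

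\begin{Lem}\label{L2}
Let $I$ have finite collision time and let $t_0\in I$. Assume that $0\le g\le C\MM^\alpha$ and
$$
g(t)\le C\Big|\int_{t_0}^t\sum_\pm\big(\BB_\pm(g,\MM^\alpha)+\BB_\pm(\MM^\alpha,g)\big)\dd s\Big|\qquad\text{for }t\in I\,.
$$
Then $g=0$.
\end{Lem}

\subsection{Existence, uniqueness and stability}

Our main result is the following.

\begin{Thm}\label{T1}
Let $\beta\in(-\D,2]$, let $\MM$ be any global Maxwellian, and let $0<\alpha<1$.

\smallskip\noindent
(a) For each $\delta>0$ there exists $\eps>0$ with the following property. If $|F^{\rm in}-\MM(0)|_1\le\eps$, then \eqref{BE} has a unique admissible solution on $[0,\infty)$ with $F(0)=F^{\rm in}$. It satisfies
$$
F\ge0\,,\qquad |F-\MM|\le\delta\MM^\alpha\,,
$$
and $F^\sharp(t)$ converges in $L^1(\RD\times\RD)$ to a limit $F^{+\infty}$ as $t\to+\infty$.

\smallskip\noindent
(b) If $\beta>1-\D$ and $\alpha<\alpha_1<1$, the solution exists whenever $|F^{\rm in}-\MM(0)|_{\alpha_1}$ is small enough, and $\|F-\MM\|_\alpha\le C|F^{\rm in}-\MM(0)|_{\alpha_1}$.

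\smallskip\noindent
(c) If $\beta\le1-\D$, there are continuous functions $\rho_\infty,u_\infty,\theta_\infty$ such that
$$
F^{+\infty}(v,x)=M[\rho_\infty(v),u_\infty(v),\theta_\infty(v)](x)\,.
$$
\end{Thm}

The exchange of $x$ and $v$ in (c) is intended. At a point $x$ and a late time $t$, all velocities are close to $x/t$, and their fluctuations are measured by $x-tv$. Thus (c) says that the gas reaches local equilibrium.

For $1-\D<\beta\le0$, solutions near large Maxwellians without rotation were constructed by Toscani \cite{To}, Goudon \cite{Go}, and Alonso and Gamba \cite{AG}. Hard spheres near a local Maxwellian were considered by Palczewski and Toscani \cite{PT}, and we claim no priority for existence alone in that case. He and Li \cite{HL} proved stability for arbitrary mass without cutoff, for $\D=3$, $-2<\beta<0$ and Sobolev data. All these results concern $\beta>1-\D$. In that range our proof is short. It uses a Gaussian weight that deteriorates with time, a device from the local theory \cite{KS}.

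The substantial part of Theorem \ref{T1} is the range $\beta\le1-\D$, called the strong collision regime in \cite{HL}. We know of no earlier nonlinear stability theorem for global Maxwellians in that regime. The closest results are for the Landau equation. Chaturvedi and Luk \cite{CL} proved linear stability in the Coulomb case, with decay of the microscopic part, and left the nonlinear problem open. X.~Li \cite{Li} proved a thermalization statement of the type (c) near vacuum, for data that are analytic in $v$ with polynomial decay. The rescaling by the local number of collisions in Section \ref{S7} also appears in \cite{Li}. Here neither small mass nor regularity is assumed.

\subsection{The critical mass}

We now ask whether one can take $\alpha=1$. Traced backwards in time, a very fast particle splits at each collision into two fast particles with orthogonal velocities. For $\beta=1$ its mean free path does not depend on its speed, so that this cascade behaves like the neutrons in a reactor \cite{MK}.

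For $n\in\SD$, draw $\omega$ with law $\hat\bb(\omega\cdot n)\dd\omega/\bar\bb$. Let $n'$ and $n'_*$ be the directions of $n-(n\cdot\omega)\omega$ and $(n\cdot\omega)\omega$, and set $P\phi(n):=\frac12\Ex[\phi(n')+\phi(n'_*)]$. Let $\sigma(y):=\bar\bb\sqrt{\det(Q/2\pi)}\,e^{-y\cdot Qy/2}$. For $\lambda>0$, define a positive operator on $C_b(\RD\times\SD)$ by
$$
\RR_\lambda\phi(y,n):=2\int_0^\infty\lambda\sigma(y-rn)\,e^{-\lambda\int_0^r\sigma(y-r'n)\dd r'}\,(P\phi)(y-rn,n)\dd r\,.
$$

\begin{Lem}\label{L3}
There is a smallest $\lambda_c\in(0,\infty)$ such that $\RR_{\lambda_c}$ has spectral radius at least $1$. Moreover
$$
\frac{\ln2}{\sup_{y,n}\int_\R\sigma(y+rn)\dd r}\le\lambda_c\le4\inf_{0\ne\chi\in C_c^1(\RD)}\left(\frac{\int\sigma^{-1}|\nabla\chi|^2\dd y}{\int\sigma\chi^2\dd y}\right)^{1/2}.
$$
\end{Lem}

The \emph{critical mass} is $m_c:=\lambda_c/\max_{t\ge0}\theta(t)^{(\D-1)/2}$. It depends only on $\hat\bb$ and on the quadratic form $q$.

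\begin{Thm}\label{T2}
(a) Assume that $1-\D<\beta<1$, or that $\beta=1$ and $m<m_c$. Then, on $[0,\infty)$,
$$
\|F-\MM\|_1\le C|F^{\rm in}-\MM(0)|_1
$$
whenever the right hand side is small enough.

\smallskip\noindent
(b) Assume that $\beta\le1-\D$, or that $\beta=1$ and $m\ge m_c$, or that $\beta>1$. Then, for all $\eps,K>0$, there exists $F^{\rm in}$ with $|F^{\rm in}-\MM(0)|_1\le\eps$ whose solution satisfies $\|F\|_1>K$.
\end{Thm}

Thus the smallness assumption in \cite[Theorem 2.1]{BGGL} is unnecessary for $\beta<1$. For hard spheres the estimate in that theorem is false for large masses, and also at the critical mass itself.

\subsection{Large time behavior and scattering}

The last two statements concern solutions of any size, in both directions of time.

\begin{Thm}\label{T3}
Let $I$ have finite collision time. Two admissible solutions on $I$ such that $F_1^\sharp(t_0)=F_2^\sharp(t_0)$ for some $t_0\in I$ are equal.
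\end{Thm}

For $t_0=\pm\infty$, this says that the maps $\TT^\pm:F^{\rm in}\mapsto F^\sharp(\pm\infty)$ are one-to-one for all $\beta\in(1-\D,2]$. This was proved in \cite[Theorem 2.5]{BGGL} for $\beta\le0$, and left open there for hard potentials.

\begin{Thm}\label{T4}
Let $\beta\le1$ and $0<\alpha\le1$, with $(\alpha,\beta)\ne(1,1)$. Let $I$ have finite collision time, and let $\bar F$ be a mild solution on $I$ with $|\bar F|\le\MM$. There exist $\eps,C>0$ such that, for each $t_0\in I$ and each $f$ with $|f-\bar F^\sharp(t_0)|_\alpha\le\eps$, there is a unique admissible solution on $I$ with $F^\sharp(t_0)=f$. Two such solutions satisfy $\|F_1-F_2\|_\alpha\le C|f_1-f_2|_\alpha$.
\end{Thm}

Take $1-\D<\beta\le1$, $\bar F=\MM$, $I=[-\infty,+\infty]$ and $t_0\in\{-\infty,0,+\infty\}$. It follows that $\TT^\pm$ and the scattering operator $\TT^+\circ(\TT^-)^{-1}$ are bi-Lipschitz maps between neighborhoods of $\MM(0)$, whatever the mass. Local surjectivity beyond small mass is the question raised in the conclusion of \cite{BGGL}. By Theorem \ref{T1}(c), it fails for $\beta\le1-\D$.

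\section{Proofs of Lemmas \ref{L1}, \ref{L2} and \ref{L3}}

\begin{proof}[Proof of Lemma \ref{L1}]
Statement (a) follows from $\MM'\MM'_*=\MM\MM_*$ and the change of variables $v_*\mapsto w_*$. With $\mu:=M[1,0,1]$, the same two facts give
$$
\frac{\Lambda_\alpha}{\AA(\MM)}\le\frac C{\<w\>^\beta}\iint\bb(w-w_*,\omega)\mu(w_*)^\alpha\big(\mu(w')^{1-\alpha}+\mu(w'_*)^{1-\alpha}+\mu(w)^{1-\alpha}\big)\dd\omega\dd w_*\,.
$$
The measures $\<w\>^{-\beta}|w-w_*|^\beta\mu(w_*)^\alpha\dd w_*$ are uniformly bounded and tight. Let $\vartheta$ be the angle between $\omega$ and $w-w_*$. Then $|w'-w_*|=|w-w_*|\sin\vartheta$ and $|w'_*-w_*|=|w-w_*||\cos\vartheta|$. Hence, for bounded $w_*$ and a.e. $\vartheta$, the last factor tends to $0$ as $|w|\to\infty$. This proves (b).

By \eqref{ids}, $\theta|w|\le|\X y|+C\theta|y|$. Along a characteristic, $\theta^{-3/2}\X y_i$ is affine in $t$, so $y_i$ has at most two intervals of monotonicity. Therefore $\int|\X y_i|e^{-cy_i^2}\dd t\le2\sqrt{\pi/c}$. Since $\theta\in L^1(\R)$, (c) follows.
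\end{proof}

\begin{proof}[Proof of Lemma \ref{L2}]
Let $\Theta(t):=|\int_{t_0}^t\theta^{\gamma/2}|$. On the part of $I$ where $K\Theta\le\alpha/2$, set $N:=e^{-(\alpha-K\Theta)(1+q)}$ and $d:=\|g/N\|_{L^\infty}<\infty$. Since $\MM^\alpha\le CN$ and $\beta\le2$, Lemma \ref{L1}(a) bounds the integrand by
$$
Cd\,\theta^{\gamma/2}(1+q)N=CK^{-1}d\,|\X N|\,,
$$
with $C$ independent of $K$ and $t_0$. Hence $d\le Cd/K$, and $d=0$ if $K=2C$. Finitely many such steps cover $I$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L3}]
The map $\lambda\mapsto\RR_\lambda$ is norm continuous, and the spectral radius is upper semicontinuous. So the set of $\lambda>0$ where it is at least $1$ is closed. If $\tau$ is the supremum in the statement, then $\|\RR_\lambda\|\le2(1-e^{-\lambda\tau})$. This gives the lower bound.

Suppose that $\RR_\lambda$ has spectral radius less than $1$. Then $\phi:=\sum_{k\ge0}\RR_\lambda^k1\ge1$ is bounded and continuous, and $n\cdot\nabla\phi=\lambda\sigma(2P\phi-\phi+1)$. Thus $\psi:=\ln\phi$ satisfies $n\cdot\nabla\psi\ge\lambda\sigma(2P\phi/\phi-1)$.

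Draw $n$ uniformly on $\SD$, and then $\tilde n$ according to the transition operator $P$. The law of $(n,\tilde n)$ is invariant under the orthogonal group, hence under the exchange of $n$ and $\tilde n$. Also $\Ex[\tilde n\,|\,n]=\varkappa n$, where $\varkappa=\frac12\Ex[\sin\vartheta+|\cos\vartheta|]<\frac34$. Write $\tilde\psi=\psi(y,\tilde n)$ and $j(y):=\Ex[n\psi]$. Then $(1-\varkappa)j=\Ex[n(\psi-\tilde\psi)]$, and in the sense of distributions
$$
\operatorname{div}j\ge\lambda\sigma\big(2\Ex\cosh(\psi-\tilde\psi)-1\big)\ge\lambda\sigma\big(1+\Ex(\psi-\tilde\psi)^2\big)\ge\lambda\sigma\big(1+\tfrac1{16}|j|^2\big)\,.
$$
Test against $\chi^2$ and use $2|\chi||\nabla\chi||j|\le\frac1{16}\lambda\sigma\chi^2|j|^2+16|\nabla\chi|^2/(\lambda\sigma)$. The result is $\lambda^2\int\sigma\chi^2\le16\int\sigma^{-1}|\nabla\chi|^2$. This proves the existence of $\lambda_c$ and the upper bound.
\end{proof}

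\section{Finite collision time: proofs of Theorems \ref{T3}, \ref{T4} and \ref{T1}(b)}

\begin{proof}[Proof of Theorem \ref{T3}]
Apply Lemma \ref{L2} to $g=|F_1-F_2|$.
\end{proof}

The negative part $F_-$ of an admissible solution satisfies
$$
\X F_-\le\BB_+(F_-,|F|)+\BB_+(|F|,F_-)+F_-\AA(|F|)\,.
$$
By Lemma \ref{L2}, nonnegativity propagates forward in time. This settles uniqueness and nonnegativity in Theorem \ref{T1} for all $\beta$.

If $\bar F$ is a solution, then $\bar F+g$ is a solution if and only if
\begin{equation}\label{geq}
\X g+\AA(\bar F)g=\big[\BB_+(\bar F,g)+\BB_+(g,\bar F)-\bar F\AA(g)\big]+\BB(g,g)\,.
\end{equation}
Inverting the left hand side gives an equation $g=g_0+L_1g+L_2(g,g)$. If $\|L_1\|<1$ and $L_2$ is bounded, the contraction principle provides, for small $g_0$, a small solution which is a Lipschitz function of $g_0$.

\begin{proof}[Proof of Theorem \ref{T4}]
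If $\beta\ge0$, then $\gamma\ge2$ and $\theta^{\gamma/2}\le C\theta$. Hence, for all $\beta\le1$, Lemma \ref{L1} shows that $\int_I\AA(\MM)\dd t$ and $\int_I\AA(\MM^\alpha)\dd t$ are bounded by a constant $C_0$. Since $(\alpha,\beta)\ne(1,1)$, it also shows that for each $\eta>0$
$$
\Lambda_\alpha\le\eta\,\theta\<w\>e^{-c|y|^2}+C_\eta\theta^{\gamma/2}\,.
$$
Choosing $\eta$ small, we can divide $I$ into finitely many closed intervals $J$ such that $e^{C_0}\int_J\Lambda_\alpha\dd t\le\frac12$ on every characteristic. On each $J$, with data at any time of $J$, we have $\|L_1\|\le\frac12$ and $\|L_2\|\le2C_0e^{C_0}$ for the norm $\|\cdot\|_\alpha$. We solve \eqref{geq} on these intervals in turn, starting from $t_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1} for $\beta>1-\D$]
Let $\Theta(t):=\int_0^t\theta^{\gamma/2}$ and $\eta:=(\alpha_1-\alpha)/\Theta(\infty)$, and set
$$
N:=e^{K\Theta-(\alpha_1-\eta\Theta)q}\,,\qquad\text{so that}\qquad\X N=\theta^{\gamma/2}(K+\eta q)N\,.
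$$
Take $\bar F=\MM$ and $|g|\le N$. By Lemma \ref{L1}, the bracket in \eqref{geq} is bounded by $C\varpi(|w|)\<w\>^2\theta^{\gamma/2}N$. This is at most $\frac12\X N$ once $K$ is large. With $K$ fixed, $\BB_\pm(N,N)\le C\,\X N$. The integrating factor is at most $1$ forward in time. So $\|L_1\|\le\frac12$ and $L_2$ is bounded on $NL^\infty$. This proves (b), which implies (a).
\end{proof}

\section{The critical mass: proof of Theorem \ref{T2} for $\beta>1-\D$}

Given an initial time $t_0$, set $\GG\zeta:=\iint\bb\MM_*(\zeta'+\zeta'_*)$ and
$$
\KK\zeta:=\int_{t_0}^te^{-\int_s^t\AA(\MM)}\,\GG\zeta\dd s\,,\qquad\KK_*\zeta:=\int_{t_0}^te^{-\int_s^t\AA(\MM)}\,\AA(\MM\zeta)\dd s\,.
$$
In this section $\lambda(t):=m\theta(t)^{(\D-1)/2}$, so that $\bar\bb\rho(x,t)=\lambda(t)\sqrt{\theta(t)}\,\sigma(y)$.

\begin{proof}[Proof of (a)]
For $\beta<1$, use Theorem \ref{T4} with $\alpha=1$. Let $\beta=1$ and $m<m_c$. We claim that each $t_1\in[0,\infty]$ has a neighborhood $J$ on which
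\begin{equation}\label{super}
(\KK+\KK_*)\zeta\le k\zeta\qquad\text{for all }t_0\le t\text{ in }J\,,
\end{equation}
with some $k<1$ and some $\zeta$ bounded above and below by positive constants. The quadratic terms of \eqref{heq} contribute a bilinear map of norm at most $2$ on $L^\infty$. So the claim allows us to solve \eqref{heq} on $J$ by contraction in $\zeta L^\infty$, and (a) follows from the compactness of $[0,\infty]$.

For $t_1=\infty$ take $\zeta=1$, since $\int_J\AA(\MM)\le C\sup_J\theta^{(\D-1)/2}$ by Lemma \ref{L1}.

Let $t_1<\infty$ and $\RR:=\RR_{\lambda(t_1)}$. As $\lambda(t_1)<\lambda_c$, the series $\phi:=\sum_{k\ge0}\RR^k1$ converges in $C_b$, and $\RR\phi=\phi-1$. Write $\phi^\flat(v,x):=\phi(\sqrt{\theta(t_1)}\,x,v/|v|)$. As $|v|\to\infty$ and $t\to t_1$,
$$
|v|^{-1}\AA(\MM)-\bar\bb\rho(x,t_1)\to0\,,\qquad|v|^{-1}\GG\phi^\flat-2\bar\bb\rho(x,t_1)(P\phi)^\flat\to0\,.
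$$
Indeed, for fixed $v_*$ and a.e. fixed collision angle, the directions of $v'$ and $v'_*$ approach $n'$ and $n'_*$. The convergence is uniform for bounded $x$, and all four terms are $O(e^{-c|x|^2})$. So both differences are $o(1)e^{-c|x|^2/2}$. Parametrizing the characteristic by arclength, we obtain, for $V$ large and $J$ small,
$$
\KK\phi^\flat\le(\RR\phi)^\flat+\tfrac14=\phi^\flat-\tfrac34\qquad\text{for }|v|>V\,.
$$
Set $\zeta:=\phi^\flat$ for $|v|>V$ and $\zeta:=\frac18$ otherwise, so that $\zeta\le\phi^\flat$. For $|v|>V$ we have $\AA(\MM\one_{|\cdot|>V})\le o(1)|v|e^{-c|x|^2}$ as $V\to\infty$. Hence $\KK_*\zeta\le\frac14$ and $(\KK+\KK_*)\zeta\le\zeta-\frac12$ there. For $|v|\le V$ we have $(\KK+\KK_*)\zeta\le C_V|J|\le\frac12\zeta$ after shrinking $J$. This proves \eqref{super}.
\end{proof}

\begin{proof}[Proof of (b) for $\beta\ge1$]
Fix a small $\eps>0$, and let $F$ be the solution with data $\MM(0)(1+\eps\one_{|v|>R})$. We show that $\|F\|_1\to\infty$ as $R\to\infty$.

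\emph{Step 1: a linear lower bound.} Theorem \ref{T1}(b) gives $\|F-\MM\|_{1/2}\le Ce^{-cR^2}$, and therefore
$$
|\AA(F-\MM)|\le Ce^{-cR^2}\theta^{\gamma/2}(1+q)\,.
$$
Since $\X F\ge-\AA(F)F$, the function $\psi:=\ln(F/\MM)$ satisfies $|\psi|\le C(1+q)$. The inequality $e^z\ge1+z$ yields
$$
\X\psi=\iint\bb\MM_*e^{\psi'+\psi'_*-\psi}-\AA(F)\ge\GG\psi-\AA(\MM)\psi-\AA(F-\MM)\,.
$$
Because $1+q$ is a collision invariant, $(\GG-\AA(\MM))(1+q)=\AA((1+q)\MM)\le C\theta^{\gamma/2}(1+q)$. Hence, for $C_1$ large and independent of $R$, the function
$$
\Psi:=\psi+C_1e^{-cR^2}(1+q)\exp\Big(C_1\int_0^t\theta^{\gamma/2}\Big)
$$
satisfies $\X\Psi+\AA(\MM)\Psi\ge\GG\Psi$. With $t_0=0$ and $e_R:=\one_{|v|>R}\,e^{-\int_0^t\AA(\MM)}$, this gives $\Psi\ge\ln(1+\eps)e_R+\KK\Psi$. Lemma \ref{L2}, applied to $\MM\Psi_-$, shows that $\Psi\ge0$. By iteration,
\begin{equation}\label{low}
\ln\frac F\MM\ge\ln(1+\eps)\sum_{k\ge0}\KK^ke_R-Ce^{-cR^2}(1+q)\,.
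\end{equation}
Parametrize $\omega$ in a frame attached to $v-v_*$, so that its law is fixed. Fatou's lemma then shows that each $\KK^ke_R$ is lower semicontinuous. It is therefore enough to find points $(v_R,x_R,t_R)$ at which $q=O(R^4)$ and the series in \eqref{low} tends to infinity.

\emph{Step 2: $\beta=1$ and $m\ge m_c$.} Since $\lambda(t)\to0$ at infinity, there is $t_c\ge0$ with $\lambda(t_c)=\lambda_c$. Say that a sequence $(v_R,x_R,t_R)$ has type $(y,n)$ if
$$
|v_R|/R\to\infty\,,\quad t_R\to t_c\,,\quad t_R|v_R|\to\infty\,,\quad\sqrt{\theta(t_c)}\,x_R\to y\,,\quad v_R/|v_R|\to n\,.
$$
We claim that $\liminf\KK^ke_R\ge c\,\RR_{\lambda_c}^k1(y,n)$ along every such sequence, with $c$ independent of $k$. For $k=0$ this is Lemma \ref{L1}(c). For the inductive step, substitute $s=t_R-r/(\sqrt{\theta(t_c)}|v_R|)$ in the definition of $\KK$. For fixed $r$ and $v_*$ and a.e. angle, the points with velocities $v'$ and $v'_*$ form sequences of types $(y-rn,n')$ and $(y-rn,n'_*)$. Fatou's lemma gives the claim.

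The function $\phi:=\sum_k\RR_{\lambda_c}^k1$ is unbounded. Otherwise $\RR_{\lambda_c}\phi=\phi-1\le(1-1/\sup\phi)\phi$, and $\|\RR_{\lambda_c}^k\|=\sup\RR_{\lambda_c}^k1$ would decay geometrically. We conclude by taking $v_R=R^2n$, $x_R=y/\sqrt{\theta(t_c)}$ and $t_R=t_c+1/R$, with $\phi(y,n)$ as large as we please.

\emph{Step 3: $\beta>1$.} Now say that a sequence has type $z>0$ if $|v_R|/R\to\infty$, $x_R\to0$ and $\bar\bb\rho(0,0)|v_R|^\beta t_R\to z$. Then $t_R|v_R|\to0$, so the positions along the characteristic tend to $0$. The same induction gives $\liminf\KK^ke_R\ge\RR_\infty^ke_\infty(z)$, where $e_\infty(z):=e^{-z}$ and
$$
\RR_\infty\phi(z):=\int_0^ze^{z'-z}\,\Ex\big[\phi(z'\sin^\beta\vartheta)+\phi(z'|\cos\vartheta|^\beta)\big]\dd z'\,.
$$
Let $\phi:=\sum_k\RR_\infty^ke_\infty$. From $1\le e_\infty+\RR_\infty1$ and $\RR_\infty^k1\le(2z)^k/k!$ we get $\phi\ge1$. From $\phi\ge\RR_\infty\phi$ and Fatou's lemma we get $\liminf_{z\to\infty}\phi\ge2\liminf_{z\to\infty}\phi$. Hence $\phi(z)\to\infty$, and we conclude as before with $|v_R|=R^2$.
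\end{proof}

\section{Very soft potentials: stability in a shrinking cone}\label{S6}

From now on $\beta\le1-\D$, so that $0<\gamma\le1$. In Section \ref{S7} the problem is reduced locally to
\begin{equation}\label{loc}
\partial_sf+\lambda(s)\,v\cdot\nabla_xf=\BB(f,f)\,,\qquad s\ge s_0\,.
\end{equation}
Here $s$ counts collisions, and the mean free path $\lambda$ is positive, continuous and nonincreasing, with
\begin{equation}\label{ell}
\ell(s):=\int_s^\infty\lambda\le\frac{s\lambda(s)}{1+\gamma}\,.
\end{equation}
All constants in this section are independent of $\lambda$. Set $r(s):=\ell(s)\ln s$. By \eqref{ell},
\begin{equation}\label{cone}
s^{1+\gamma}\ell(s)\text{ is nonincreasing},\qquad-r'\ge(\ln s-1)\lambda\,.
\end{equation}

The quadratic term in \eqref{loc} is not integrable in time, because the hydrodynamic part of the perturbation does not decay. We shall show instead that, on the ball $|x|<r(s)$, the distance from $f$ to a suitable \emph{constant} Maxwellian decays faster than $1/s$. The smooth part of $f$ flattens because the ball shrinks, and the rough part is damped by collisions. This is an iteration in the style of Campanato \cite{Ca}. Its linear ingredients are a splitting as in \cite{GMM}, the double Duhamel argument of Vidav and Guo \cite{Vi,Gu}, and the Wiener algebra, used for kinetic equations in \cite{DLSS}.

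\subsection{Norms and statement}

Write $M_U:=M[U]$ for $U=(\rho,u,\theta)$, and let $U_0:=(1,0,1)$ and $\mu:=M_{U_0}$. Let $Y$ be the space of functions of $v$ with norm $\|g\|:=\|g/\mu^{2/3}\|_{L^\infty}$. The function $\nu:=\AA(\mu)\asymp\<v\>^\beta$ is smooth and bounded, and $\|\nu^{-1}\BB(g,h)\|\le C\|g\|\|h\|$. For functions of $(v,x)$, set
$$
\|g\|_\infty:=\operatorname*{ess\,sup}_x\|g(x)\|\,,\qquad\|g\|_{A(r)}:=\int(1+r|k|)\|\hat g(k)\|\dd k\quad\text{if }g=\int e^{ik\cdot x}\hat g(k)\dd k\,.
$$
With $N:=2\D+7$, define
$$
[g]_s:=\inf\big\{\|g_1\|_{A(r(s))}+s^N\|g_2\|_\infty\ :\ g=g_1+g_2\text{ for }|x|<r(s)\big\}\,.
$$
This quantity bounds $\|g(x)\|$ for a.e. $|x|<r(s)$. Since $1+r|k|$ is submultiplicative,
\begin{equation}\label{alg}
[\BB(g,h)]_s\le C[g]_s[h]_s\,.
\end{equation}
Fix a smooth function $\chi$ equal to $1$ on $\{|x|\le1\}$ and supported in $\{|x|<2\}$. Integration by parts gives
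\begin{equation}\label{sob}
\|\chi(\cdot/r)g\|_{A(r)}\le C\max_{|j|\le\D+2}\ \sup_{|x|<2r}r^{|j|}\|\partial_x^jg(x)\|\,.
\end{equation}

\begin{Prop}\label{P}
Let $p:=1+\gamma/2$. For each $C_*$ there exist $S$ and $C$ with the following property. Let $S\le s_0<\bar s\le\infty$, and let $f$ be a mild solution of \eqref{loc} in the cone $\{s_0\le s<\bar s,\ |x|<r(s)\}$. Assume that $|f|\le C_*\mu^{3/4}$ there and that $[f(s_0)-\mu]_{s_0}\le s_0^{-p}$. Then there exists $U$ with $|U-U_0|\le C/s_0$ such that
$$
\|f(x,s)-M_U\|\le C/s\qquad\text{for }s_0\le s<\bar s\text{ and a.e. }|x|<r(s)\,.
$$
\end{Prop}

\subsection{The linearized operator}

Let $U$ range over a small neighborhood $\UU$ of $U_0$. Then $U\mapsto M_U$ is smooth with values in $\mu^{3/4}L^\infty$, and $Y$ embeds uniformly in $H_U:=L^2(M_U^{-1}\dd v)$. The operator $L_Ug:=\BB(M_U,g)+\BB(g,M_U)$ is self-adjoint and nonpositive on $H_U$. Its null space $Z_U:=M_U\operatorname{span}\{1,v_i,|v|^2\}$ is the tangent space to the Maxwellians at $M_U$. We use the classical coercivity estimate
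\begin{equation}\label{coer}
-(L_Ug,g)_{H_U}\ge c\,(\nu g,g)_{H_U}\qquad\text{for }g\perp Z_U\,.
\end{equation}
See \cite[Theorem 1.1]{Mo} for $U=U_0$; the general case follows by translation and scaling. This is the only use of the assumption $\hat\bb>0$.

\begin{Lem}\label{Lsplit}
If $\UU$ is small enough, then $L_U=-\nu+\K+\E_U$, where $\K$ has a kernel $\mathsf k\in C_c^\infty(\R^{2\D})$ and, as operators on $Y$,
$$
\|\nu^{-1}\K\|\le C_1\,,\qquad\|\nu^{-1}\E_U\|\le\eta\,,\qquad2\eta(1+2C_1)\le\tfrac14\,.
$$
\end{Lem}

\begin{proof}
For $g=\mu^{2/3}\phi$ and $z=v-v_*$, we have
$$
\frac{(L_{U_0}+\nu)g}{\nu\mu^{2/3}}=\frac1\nu\iint\bb(z,\omega)\mu_*^{2/3}\big((\mu')^{1/3}\phi'_*+(\mu'_*)^{1/3}\phi'-\mu^{1/3}\phi_*\big)\dd\omega\dd z\,.
$$
The three densities are continuous functions of $v$ with values in $L^1(\dd\omega\dd z)$. They tend to $0$ as $|v|\to\infty$ by the proof of Lemma \ref{L1}(b). The maps sending $(z,\omega)$ to $(z\cdot\omega)\omega$ and to $z-(z\cdot\omega)\omega$ preserve absolute continuity of measures, because they commute with orthogonal maps and multiply $|z|$ by $|\cos\vartheta|$ and $\sin\vartheta$. So the right hand side is an integral operator in $\phi$ with kernel in $C_0(\RD;L^1(\RD))$. The functions in $C_c^\infty(\R^{2\D})$ are dense in that space.

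Take $C_1:=\|\nu^{-1}(L_{U_0}+\nu)\|+1$, then $\eta$, and approximate the kernel within $\eta/2$. Finally use $\|\nu^{-1}(L_U-L_{U_0})\|\le C|U-U_0|$.
\end{proof}

\subsection{One linear step}

Let $s_0$ be large, and set
$$
\kappa:=\frac\gamma{6N+6}\,,\qquad s_1:=s_0^{1+\kappa}\,,\qquad R:=\tfrac12\ln s_0\,,\qquad\one_R:=\one_{|v|\le R}\,,\qquad\nu_R:=\tfrac12\min_{|v|\le R}\nu\,.
$$
A quantity is \emph{negligible} if it is $O(s_0^{-j})$ for every $j$. Examples are $e^{-cR^2}$ and $e^{-c\nu_Rs_0}$, since $\nu_R\asymp R^\beta$.

Fix $U\in\UU$ and let $L:=\one_RL_U\one_R$. For $s_0\le s'\le s\le s_1$, let $G(s,s')$ be the propagator of
$$
\partial_sg+\lambda v\cdot\nabla_xg=Lg
$$
on functions supported in $|v|\le R$. It commutes with convolutions in $x$, and we write $G(e^{ik\cdot x}\phi)=e^{ik\cdot x}G_k\phi$. By \eqref{cone}, the values of $G(s,s')g$ on $|x|<r(s)$ depend only on those of $g$ on $|x|<r(s')$.

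\begin{Lem}\label{Llin}
(a) $\|G_k(s,s')\phi\|\le C\|\phi\|$ for all $k\in\RD$.

\noindent
(b) There is a bounded linear map $\phi\mapsto\psi\in Z_U$ such that $\|G_0(s_1,s_1/2)\phi-\psi\|/\|\phi\|$ is negligible.

\noindent
(c) There is a constant $C_2$ such that, if $g$ has no spatial frequencies in $|k|<k_0$ and $k_0\lambda(s)\ge C_2$, then $\|G(s,s')g\|_\infty\le Ce^{-\nu_R(s-s')}\|g\|_\infty$.

\noindent
(d) For every $g$, one has $[G(s,s')g]_s\le C\big(s^{2\D+5}+s^Ne^{-\nu_R(s-s')}\big)\|g\|_\infty$.
\end{Lem}

\begin{proof}
Let $\J$ be the inverse of $\partial_s+\lambda v\cdot\nabla_x+\nu$ with zero data at $s'$, and let $\E:=\one_R\E_U$. A solution satisfies
\begin{equation}\label{duh}
g=g^0+\J\E g+\J\K g\,,
\end{equation}
where $g^0$ is the damped free evolution of the data. Consider the norms $\sup_se^{a(s-s')}\|g(s)\|_\infty$ with $0\le a\le\nu_R$. In each of them $\|\J\nu\|\le2$, hence $\|\J\E\|\le2\eta$ and $\|\J\K\|\le2C_1$.

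(a) The $H_U$ norm of $G_k\phi$ does not increase, and $\|\nu^{-1}\K g\|\le C\|g\|_{H_U}$. Insert this in \eqref{duh} and absorb $\J\E g$.

(b) Let $\Pi$ be the orthogonal projection of $H_U$ onto $\one_RZ_U$. For $\psi\in Z_U$ we have $L\one_R\psi=-\one_RL_U(1-\one_R)\psi$. So $L\Pi:H_U\to Y$ has negligible norm. The same is true of its adjoint $\Pi L$, because the two norms are uniformly equivalent on $\one_RZ_U$.

Let $g:=G_0(s,s')\phi$ and $g^\perp:=g-\Pi g$, with $\|\phi\|=1$ and $s'=s_1/2$. Then $\partial_s\Pi g$ and $\partial_sg^\perp-Lg^\perp$ are negligible in $Y$. Since $g^\perp\perp Z_U$, \eqref{coer} gives $\|g^\perp\|_{H_U}\le Ce^{-c\nu_R(s-s')}$ up to a negligible term, with $c\le1$. Now use \eqref{duh} for $g^\perp$. Invert $I-\J\E$ with $a=c\nu_R$ on the decaying terms, and with $a=0$ on the negligible ones. This gives the same bound in $Y$. Define $\psi$ by $\one_R\psi=\Pi\phi$, and note that $(1-\one_R)\psi$ is negligible.

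(c) Substituting \eqref{duh} in its own last term, we get
$$
g=(I+\J\K)(g^0+\J\E g)+\J\K\J\K g\,.
$$
Since $2\eta(1+2C_1)\le\frac14$, it suffices to show that $\J\K\J\K$ has norm at most $\frac14$, for $a=\nu_R$, on functions without frequencies in $|k|<k_0$. For $s'\le t\le s$ we have
$$
\K\J\K g(v,x,t)=\int_{s'}^t\!\iint\mathsf k(v,v_1)e^{-\nu(v_1)(t-\tau)}\mathsf k(v_1,v_2)\,g(v_2,x-\Delta v_1,\tau)\dd v_1\dd v_2\dd\tau\,,
$$
where $\Delta:=\ell(\tau)-\ell(t)\ge\lambda(s)(t-\tau)$. The integral in $v_1$ is a convolution in $x$ with a function $\Delta^{-\D}\zeta(x/\Delta)$, where $\|\zeta\|_{W^{1,1}}\le Ce^{-c(t-\tau)}$.

Let $\Phi_b$ be the Fourier multiplier $\chi(k/b)$. Since $\Phi_{k_0/4}g=0$, we may apply $I-\Phi_{k_0/4}$ to the convolution kernel. Its $L^1$ norm is then at most
$$
Ce^{-c(t-\tau)}\min\Big(1,\frac1{k_0\Delta}\Big)\le Ce^{-c(t-\tau)}\min\Big(1,\frac1{C_2(t-\tau)}\Big)\,.
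$$
Here $c$ and $C$ do not depend on $R$, so $\nu_R\le c/2$ for large $s_0$. The integral of this bound against $e^{\nu_R(t-\tau)}\dd\tau$ tends to $0$ as $C_2\to\infty$. As $v$ and $v_2$ range over a fixed compact set, (c) follows.

(d) Choose $s'=t_0\le\dots\le t_n=s$ with $t_j-t_{j-1}\le1$ and $n\le s$. Let $k_j:=C_2/\lambda(t_j)$, and write
$$
g=\sum_{j=0}^ng_j+(I-\Phi_{k_n})g\,,\qquad g_0:=\Phi_{k_0}g\,,\quad g_j:=(\Phi_{k_j}-\Phi_{k_{j-1}})g\,.
$$
By (c), the last piece contributes $Cs^Ne^{-\nu_R(s-s')}\|g\|_\infty$. Next, $\|G(t_j,s')g_j\|_\infty\le C\|g\|_\infty$. For $j\ge1$ this follows from (c) on $[s',t_{j-1}]$ and from the boundedness of $L$ on $[t_{j-1},t_j]$.

The function $G(t_j,s')g_j$ has frequencies in $|k|\le2k_j$, and $k_jr(t_j)\le C_2s\ln s\le s^2$ by \eqref{ell}. By Bernstein's inequality and \eqref{sob}, it agrees on $|x|<r(t_j)$ with a function whose $A(r(t_j))$ norm is at most $Cs^{2\D+4}\|g\|_\infty$. By (a) and the finite speed of propagation, this bound persists from $t_j$ to $s$. Summing over $j$ gives (d).
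\end{proof}

\begin{Lem}\label{Lstep}
One has $[G(s,s')g]_s\le Cs_0^{\kappa N}[g]_{s'}$. Moreover, there exists $\psi\in Z_U$, independent of $x$, with $\|\psi\|\le C[g]_{s_0}$ and
$$
[G(s_1,s_0)g-\psi]_{s_1}\le Cs_0^{-\kappa(1+\gamma)}[g]_{s_0}\,.
$$
\end{Lem}

\begin{proof}
Split $g=g_1+g_2$ almost optimally, with both parts supported in $|v|\le R$. The first estimate follows from Lemma \ref{Llin}(a) for $g_1$ and (d) for $g_2$. Since $\kappa(2\D+5)\le1$, (d) also gives $[G(s_1,s_0)g_2]_{s_1}\le Cs_0^{-1}[g]_{s_0}$, which is sufficient for the second estimate.

Now consider one mode $e^{ik\cdot x}\phi$ of $g_1$. By Duhamel's formula and (a),
$$
\|G_k(s_1,s_1/2)-G_0(s_1,s_1/2)\|\le C|k|R\,\ell(s_1/2)\,.
$$
Apply (b) to $G_k(s_1/2,s_0)\phi$, and call $\psi_k$ the resulting element of $Z_U$. We have $\int(1+|\xi|)|\hat\chi(\xi-rk)-\hat\chi(\xi)|\dd\xi\le Cr|k|$. So replacing $e^{ik\cdot x}$ by $1$ on the ball of radius $r$ costs $Cr|k|$ in $A(r)$. Altogether,
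$$
[e^{ik\cdot x}G_k(s_1,s_0)\phi-\psi_k]_{s_1}\le C\big(|k|r(s_1)+|k|R\,\ell(s_1/2)+s_0^{-1}\big)\|\phi\|\,.
$$
By \eqref{cone}, this is at most $Cs_0^{-\kappa(1+\gamma)}(1+r(s_0)|k|)\|\phi\|$. Integrate in $k$.
\end{proof}

\subsection{The nonlinear iteration}

\begin{proof}[Proof of Proposition \ref{P}]
Assume more generally that $[f(s_0)-M_U]_{s_0}\le s_0^{-p}$ for some $U\in\UU$. Since $|f|+M_U\le C\mu^{3/4}$, the function $(1-\one_R)(f-M_U)$ is negligible in $Y$. Thus, in the cone and for $s\le s_1$, the function $g:=\one_R(f-M_U)$ satisfies
$$
g(s)=G(s,s_0)g(s_0)+\int_{s_0}^sG(s,s')\big(\one_R\BB(g,g)+e\big)(s')\dd s'\,,
$$
where $\|e\|_\infty$ is negligible.

Solve this equation by Picard iteration in the norm $\sup_s[\,\cdot\,]_s$. All the splittings above are given by explicit linear formulas, so the iteration can be carried out on pairs $(g_1,g_2)$, and no question of measurability arises. By Lemma \ref{Lstep} and \eqref{alg}, the source has size $O(s_0^{\kappa N-p})$ and the bilinear term has norm $O(s_0^{1+\kappa+\kappa N})$. The product of these is small because $\kappa(3N+3)=p-1$, so the iteration converges. The limit equals $g$ in the cone, since bounded solutions are unique by Gronwall's inequality. Therefore
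\begin{equation}\label{mid}
[f(s)-M_U]_s\le Cs_0^{\kappa N-p}\le C/s_1\qquad\text{for }s\le s_1\,,\ s<\bar s\,,
\end{equation}
and the integral term is $O(s_0^{1+\kappa+3\kappa N-2p})=O(s_0^{-p-2\kappa})$.

If $s_1<\bar s$, take $\psi$ from Lemma \ref{Lstep}. Choose $U'$ with $|U'-U|\le Cs_0^{-p}$ and $\|M_{U'}-M_U-\psi\|\le Cs_0^{-2p}$. For $S$ large,
$$
[f(s_1)-M_{U'}]_{s_1}\le Cs_0^{-p-\kappa(1+\gamma)}=Cs_0^{-\kappa\gamma/2}s_1^{-p}\le s_1^{-p}\,.
$$
So the argument can be repeated at the times $s_{n+1}:=s_n^{1+\kappa}$, starting from $U_0$. The parameters satisfy $|U_{n+1}-U_n|\le Cs_n^{-p}$, and hence remain in $\UU$. Let $U$ be their last value or their limit. Then $|U-U_n|\le Cs_n^{-p}\le C/s_{n+1}$, and \eqref{mid} on each interval $[s_n,s_{n+1}]$ gives the conclusion.
\end{proof}

\section{Very soft potentials: end of the proofs of Theorems \ref{T1} and \ref{T2}}\label{S7}

\subsection{Compactification of time}

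For $-1\le t<0$, set $\tilde F(v,x,t):=F(x-tv,-x/t,-1/t)$. This is the classical projective change of variables. It preserves $\dd v\dd x$, and
\begin{equation}\label{conf}
\tilde F^\sharp(v,x,t)=F^\sharp(x,-v,-1/t)\,,\qquad\X\tilde F=|t|^{\gamma-2}\BB(\tilde F,\tilde F)\,.
\end{equation}
The function $\tilde\MM$ is the global Maxwellian with parameters $(a_2,-a_1,a_0,B)$. We drop the tildes, so that $q,\theta,w,y$ now refer to this Maxwellian, and $\theta\asymp1$ on $[-1,0]$. Equation \eqref{heq} becomes
\begin{equation}\label{heq2}
\X h=|t|^{\gamma-2}\big(\NN(h)-\AA(\MM)h\big)\,.
\end{equation}
By Theorem \ref{T4} on the bounded interval $[0,1/T]$ of original time, small values of $\|h\|_{L^\infty}$ can be transferred in both directions between the original time $0$ and the new time $-T$.

Let $\eta_0:=\min(\frac15,1-\alpha)$ and
$$
W:=\exp\Big(\tfrac12\big(\eta_0-\sqrt{|t|}\,\big)|w|^2\Big)\,,\qquad|t|\le\eta_0^2/4\,.
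$$
Since $\MM W\le C\MM^\alpha$, the existence and the bound in Theorem \ref{T1}(a) follow from the next statement.

\begin{Prop}\label{P2}
For each small $\delta>0$ there exist $T,\eps'>0$ such that, if $|h(-T)|\le\eps'$, then \eqref{heq2} has a solution on $[-T,0)$ with $|h|\le\delta W$.
\end{Prop}

\subsection{Proof of Proposition \ref{P2}}

Suppose that $|h|\le\delta W$ at some $(x,t)$. As a function of $v$, $\MM W$ is a multiple of $\MM^{\alpha'}$ with $1-\eta_0\le\alpha'\le1-\eta_0/2$. Lemma \ref{L1} therefore gives $|\NN(h)|\le(\varpi(|w|)+C\delta)\,\delta W\AA(\MM)$. Hence there is $R_0\ge1$ such that, for small $\delta$,
\begin{equation}\label{src}
|\NN(h)|\le CWe^{-y\cdot Qy/2}\ \text{ for all }w\,,\qquad|\NN(h)|\le\tfrac12\delta W\AA(\MM)\ \text{ for }|w|\ge R_0\,.
\end{equation}
The remaining constants will be chosen in this order: $S$ large, $R_1$ large, $T$ small, $\eps'\le\delta/4$ small.

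Replace the argument of $\NN$ in \eqref{heq2} by its truncation to $[-\delta W,\delta W]$. As $\beta<0$, the resulting equation is globally Lipschitz in $e^{\eta_0q}L^\infty$ on compact subintervals of $[-T,0)$. It has a solution $h$ on $[-T,0)$, whose source term obeys \eqref{src}. We must show that the truncation is inactive. Let $t_1\le0$ be the largest time such that $z:=|h|/W\le\delta$ on $[-T,t_1)$. Divide phase space into
$$
\Omega_1:=\{|w|^2\le q/4,\ q\ge|t|^{-1/2}\}\,,\qquad\Omega_2:=\{|w|\le R_0,\ q\le|t|^{-1/2}\}\,,
$$
and the complement $\Omega_3$ of their union.

\emph{Step 1: the region $\Omega_1$.} By \eqref{ids}, $|\X|w|^2|\le C|w|\sqrt q\le Cq$. Suppose that $|w|^2\le q/4$ at time $t$. For $T$ small, $|w|^2\le q/2$ on the whole backward characteristic, and so $We^{-y\cdot Qy/2}\le e^{-q/2}$ there. By \eqref{src},
\begin{equation}\label{far}
|h|\le\eps'+C|t|^{-1}e^{-q/2}\qquad\text{wherever }|w|^2\le q/4\,.
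\end{equation}
In $\Omega_1$ we have $|t|^{-1}\le q^2$ and $q\ge T^{-1/2}$. Thus $z\le\delta/2$ in $\Omega_1$.

\emph{Step 2: the region $\Omega_3$.} For $T$ small, $|w|\ge R_0$ and $\sqrt q\le|t|^{-1/4}|w|$ in $\Omega_3$. Therefore
$$
\X W/W\ge\big(\tfrac14|t|^{-1/2}-C|t|^{-1/4}\big)|w|^2\ge0\,.
$$
By \eqref{src}, $\X z\le|t|^{\gamma-2}\AA(\MM)(\delta/2-z)$ in $\Omega_3$.

\emph{Step 3: rescaling around a point.} In Steps 3--5 we consider only times $t<t_1$, for which $F=\MM(1+h)$ solves \eqref{conf}. Fix $x_0\in\RD$, and let $(\rho_0,u_0,\theta_0)$ be the parameters of $\MM$ at $(x_0,0)$. Define $f$ by
$$
F\big(u_0+\sqrt{\theta_0}\,v,\ x_0+tu_0+\sqrt{\theta_0}\,x,\ t\big)=\rho_0\theta_0^{-\D/2}f(v,x,s)\,,\qquad s:=c_0\int_{|t|}^1\tau^{\gamma-2}\dd\tau\,,
$$
where $c_0:=\rho_0\theta_0^{\beta/2}\le Ce^{-c|x_0|^2}$. Define $\mm$ from $\MM$ in the same way. Both $f$ and $\mm$ solve \eqref{loc}, with $\lambda=|t|^{2-\gamma}/c_0$ and $\ell=|t|$. We have $\ell/\lambda=(1-\gamma)s+c_0$ and $1-\gamma<1/(1+\gamma)$. So \eqref{ell} holds for $s\ge S$, uniformly in $x_0$. Moreover $\tau^{\gamma-2}\le\tau^{-1-1/(1+\gamma)}$ for $\tau\le1$, which gives
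\begin{equation}\label{ellb}
\ell\le(2c_0/s)^{1+\gamma}\,,\qquad\text{hence}\qquad\<x_0\>^2r(s)\le Cs^{-1-\gamma}\ln s\quad\text{for }s\ge S\,.
\end{equation}

Write $\mm=M_{U(x,s)}$. Where $(\ell+|x|)\<x_0\>^2$ is small, the explicit formulas for $\rho,u,\theta$ give
$$
|U-U_0|\le C(\ell+|x|)\<x_0\>^2\,,\qquad|\partial_x^jU|\le C_j\<x_0\>^{|j|}\,.
$$
At such points $|f|+\mm\le C_*\mu^{3/4}$ with a fixed $C_*$, because $|F|\le2\MM W$ and $1-\eta_0\ge\frac45$. By \eqref{ellb}, this applies for $s\ge S$ and $|x|<2r(s)$. By \eqref{sob},
\begin{equation}\label{mflat}
[\mm(s)-\mu]_s\le Cs^{-1-\gamma}\ln s\qquad\text{for }s\ge S\,.
\end{equation}

\emph{Step 4: the first $S$ collisions.} Let $\ell_0:=\min(T,|x_0|^{-3})$. Let $s_-$ be the value of $s$ at $t=-\ell_0$, and let $s_0:=\max(s_-,S)$. We claim that
\begin{equation}\label{init}
\|f(x,s)-\mm(x,s)\|\le s_0^{-N-2}\qquad\text{for }s_-\le s\le s_0\,,\quad|x|<\ell(s)\ln s_0\,.
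\end{equation}
Note that $s_-\le c_0/\ell_0$. If $\ell_0<T$, then $|x_0|>T^{-1/3}$ and $s_-\le c_0|x_0|^3<S$. So in the case $s_-\ge S$ we have $\ell_0=T$ and $s_0\le C/T$, and \eqref{init} holds for $\eps'$ small.

Now let $s_-<S$, take $R_1\ge\ln S$, and consider the cone $|x|<R_1\ell(s)$, $s\ge s_-$. In it $(\ell+|x|)\<x_0\>^2\le CR_1T^{1/3}$ is small, so $|f|+\mm\le C_*\mu^{3/4}$. The cone contains the backward characteristics with $|v|\le R_1$, and the larger velocities contribute $Ce^{-cR_1^2}$ to the norm of $Y$. Gronwall's inequality gives
$$
\|f-\mm\|\le Ce^{CS}\big(d+e^{-cR_1^2}\big)\qquad\text{in this cone, for }s\le S\,.
$$
Here $d$ is the supremum of $|h|$ at time $-\ell_0$ over the points with rescaled coordinates $|v|\le R_1$, $|x|<R_1\ell_0$. If $\ell_0=T$, then $d\le\eps'$. Otherwise $|x_0|>T^{-1/3}$, and these points satisfy $|w|\le2R_1$ and $q\ge c|x_0|^2$. Then \eqref{far} gives $d\le\eps'+C|x_0|^3e^{-c|x_0|^2}$. Choosing $R_1$, then $T$, then $\eps'$, we obtain \eqref{init}.

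\emph{Step 5: the region $\Omega_2$.} By \eqref{mflat} and \eqref{init}, $[f(s_0)-\mu]_{s_0}\le s_0^{-p}$. So Proposition \ref{P} applies. Combining it with \eqref{mflat} and \eqref{init}, we get
\begin{equation}\label{core}
\|f(x,s)-\mm(x,s)\|\le C/S\qquad\text{for }s\ge s_-\,,\quad|x|<\ell(s)\ln S\,,
\end{equation}
with $C$ independent of $S$ and $x_0$.

Given $(v,x,t)\in\Omega_2$, take $x_0:=x-tv$. Then $|x_0|^2\le Cq\le C|t|^{-1/2}$, so that $|t|\le\ell_0$. The rescaled velocity $\bar v$ of this point satisfies $|\bar v|<2R_0$, and its rescaled position is $t\bar v$. The point thus lies in the region of \eqref{core} if $\ln S>2R_0$. Countably many $x_0$ suffice to cover $\Omega_2$ in this way. Hence $z\le|h|\le C(R_0)/S\le\delta/2$ a.e. in $\Omega_2\cap\{t<t_1\}$.

\emph{Step 6: conclusion.} Suppose that $t_1<0$. The set $\Omega_2\cap\{t\le t_1/2\}$ is compact, so $\X z$ is bounded there by some $C'$. Consider the times $t\le t_1/2$ at which $z>\delta/2$ along a given characteristic. By Steps 1, 2 and 5, at almost all of them we have $\X z\le0$ if $t<t_1$, and $\X z\le C'$ otherwise. Therefore $z\le\delta/2+C'(t-t_1)_+$ for $t\le t_1/2$. This contradicts the definition of $t_1$. \qed

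\subsection{The asymptotic state}

\begin{proof}[End of the proof of Theorem \ref{T1}]
Now Proposition \ref{P} applies with $\bar s=\infty$ for every $x_0$. It provides a Maxwellian $M^{x_0}(v)$ such that $|F(v,x,t)-M^{x_0}(v)|\le C/s$ for $s\ge s_0$ and a.e. $(v,x)$ with $|x-x_0-tu_0|<\sqrt{\theta_0}\,r(s)$. As $t\to0$, we have $s\to\infty$ locally uniformly in $x_0$.

At any fixed time, the balls attached to sufficiently close points $x_0$ overlap. So $x_0\mapsto M^{x_0}$ is continuous. The map $x_0\mapsto x_0+tu_0$ is linear and tends to the identity. It follows that $F(v,x,t)\to M^x(v)$ in $L^\infty_{\rm loc}$, and then in $L^1$ by the Gaussian bound. The function $F^\sharp(t)$ has the same limit in $L^1$. By \eqref{conf}, the solution in the original variables scatters to $F^{+\infty}(v,x)=M^v(-x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(b) for $\beta\le1-\D$]
We keep the variables \eqref{conf} and, as in \cite{CL}, prescribe the perturbation at a late time. For a small $T$ to be fixed, let
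$$
F(-T)=\MM(-T)\big(1+\eps\operatorname{sgn}(|w|^2-\D)\big)\,.
$$
By Theorem \ref{T4}, this corresponds to original data with $|F^{\rm in}-\MM(0)|_1\le C_T\eps$. For small $\eps$ the solution is global, and $F(0)$ is a local Maxwellian $M[\rho_F,u_F,\theta_F]$. We show that $F/\MM$ is unbounded.

Suppose that $F\le C\MM$. Then $\theta_F\le\theta(0)$. Also $\AA(F)$ is bounded, so $F/\MM$ is bounded below on compact subintervals of $[-T,0)$. By the H theorem, the relative entropy of $F(t)$ with respect to $\MM(t)$ is at most its value at $-T$, which is at most $m\eps^2$.

For each $t$, let $\rho_F$ and $u_F$ be the density and mean velocity of $F$, and let $j:=\int wF\dd v$. Comparing $F$ with $M[\rho_F,u_F,\theta]$ shows that the relative entropy is at least $\frac12\int|j|^2/\rho_F\dd x$. Hence
\begin{equation}\label{jb}
\int|j|^2/\rho_F\dd x\le2m\eps^2\qquad\text{for }-T\le t\le0\,.
\end{equation}
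Consider $E(t):=\iint(|w|^2-\D)F\dd v\dd x$. One has $E(-T)=c\eps$ with $c$ independent of $T$. Since $|w|^2$ is a collision invariant, \eqref{ids} gives $E'=-2\theta\int Qy\cdot j\dd x$. By \eqref{jb} and the conservation of $\iint qF$, we get $|E'|\le C\eps$ with $C$ independent of $T$. Fix $T$ so small that $E(0)\ge c\eps/2$. On the other hand,
$$
E(0)=\int\Big(\frac{|j|^2}{\rho_F}+\D\rho_F\Big(\frac{\theta_F}{\theta(0)}-1\Big)\Big)\dd x\le2m\eps^2\,.
$$
This is a contradiction for small $\eps$.
\end{proof}

\section{Conclusion and perspectives}

Global Maxwellians are stable for every mass and every cutoff exponent in $(-\D,2]$. What depends on the parameters is the persistence of the exact Gaussian tail. It can be destroyed by the multiplication of fast particles when $\beta\ge1$, and by a permanent change of local temperature when $\beta\le1-\D$.

Some questions are not settled here. For $\beta\le1-\D$, the proof does not show that $\delta$ can be taken proportional to $\eps$, and it does not identify which local equilibria occur as asymptotic states. For $\beta=1$, the threshold $m_c$ concerns forward evolution, and we have not determined the masses for which the backward problem is stable with $\alpha=1$. Finally, the cutoff assumption is used throughout, so the nonlinear problem for the Landau equation raised in \cite{CL} is not covered.

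\end{document}
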